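\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\co}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Hb}{\overline{\mathcal{H}}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cMb}{\overline{\mathcal{M}}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}

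\begin{document}

\title{Logarithmic Admissible Covers in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a log curve of characteristic $p$ with a piecewise linear function we attach a flat family of pinched curves. Maps from pinched curves embed every Hurwitz space, of any degree and with any tame or wild ramification, in a proper Deligne--Mumford stack with a perfect obstruction theory. The resulting virtual Hurwitz numbers satisfy a Frobenius formula whose number of terms is the number of $p$-regular classes of the symmetric group. We compare them with the true numbers of covers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
In characteristic zero, spaces of degree $d$ covers of curves are compactified by the admissible covers of Harris and Mumford \cite{HM}. These are log \'etale maps between log curves \cite{Mo, We}, and Kim \cite{Ki} made them part of a theory of log stable maps with perfect obstruction theories. The construction breaks down in characteristic $p\le d$. A family of separable covers may become inseparable along a component of its limit, so the stack of admissible covers is not proper. Wildly ramified covers are not log \'etale to begin with. One can take the closure in a space of stable maps \cite{AO}, but a closure comes with no deformation theory.

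Our remedy is to change the domain. Suppose that $df$ vanishes along part of the limit curve, say $df=t\eta$ with $\eta$ nowhere zero. Then the functions pulled back by $f$ lie in the ring $\co^p+t\co$, where $\co^p$ denotes the functions with zero relative differential. This ring has a flat limit which can be built from the log structure alone. We call its spectrum a \emph{pinched curve}. Maps from pinched curves have the usual two-term deformation theory. The condition that $\eta$ be nowhere zero is open, and yet it defines a proper stack.

Let $\mathbf k$ be an algebraically closed field of characteristic $p>0$, and let $2h-2+n>0$. A \emph{ramification type} $(\mu,s)$ of degree $d$ consists of partitions $\mu^i=(\mu_{ij})_j$ of $d$, for $1\le i\le n$, and integers $s_{ij}$. We require $s_{ij}=0$ if $p\nmid\mu_{ij}$, and $s_{ij}$ positive and prime to $p$ otherwise. The Hurwitz stack $\cH_h(\mu,s)$ parametrizes finite separable maps from smooth, possibly disconnected curves to smooth pointed curves $(X,y_1,\dots,y_n)$ of genus $h$. The maps are \'etale away from the $y_i$. The points $x_{ij}$ over $y_i$ are labeled, and have ramification index $\mu_{ij}$ and different exponent $\mu_{ij}-1+s_{ij}$. Every separable cover is of this form.

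\medskip
\noindent{\bf Main Theorem A.} {\em For every ramification type, the stack $\Hb_h(\mu,s)$ of pinched admissible covers is a proper DM stack over $\cMb_{h,n}$, containing $\cH_h(\mu,s)$ as an open substack. It has a relative perfect obstruction theory, which gives a virtual fundamental class of dimension
\[ 3h-3+n+\sum_{i,j}\lceil s_{ij}/p\rceil \]
extending the fundamental class of $\cH_h(\mu,s)$.}
\medskip

The stack is defined in \ref{def}. Call a partition \emph{tame} if none of its parts is divisible by $p$. If all $\mu^i$ are tame, the virtual class has a degree over $\cMb_{h,n}$. This degree, divided by $\prod_i|\Aut\mu^i|$, is the \emph{virtual Hurwitz number} $H_h(\mu^1,\dots,\mu^n)$. Unlike Gromov--Witten invariants, these numbers depend on $p$.

Let $K_\nu\in\RR[S_d]$ be the sum of the permutations of cycle type $\nu$, and put $z_\nu=|\Aut\nu|\prod_j\nu_j$. Let $V$ be the span of the $K_\nu$ with $\nu$ tame, with the inner product for which they are orthogonal and $\langle K_\nu,K_\nu\rangle=1/z_\nu$. For $\chi\in V^*$ we then have $\|\chi\|^2=\sum_\nu z_\nu\chi(K_\nu)^2$. For $d\ge2$ let $\tau=(2,1^{d-2})$, and let $T:V\to V$ be multiplication by $K_\tau$ followed by deletion of the classes which are not tame.

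\medskip
\noindent{\bf Main Theorem B.} {\em There is an orthogonal basis $\Omega$ of $V^*$, depending only on $d$ and $p$ and with $\chi(1)=1$ for all $\chi\in\Omega$, such that
\[ H_h(\mu^1,\dots,\mu^n)=\sum_{\chi\in\Omega}\|\chi\|^{2h-2}\prod_{i=1}^n\chi(K_{\mu^i}) \]
for all $h$ and all tame $\mu^i$. If $p$ is odd and $d\ge2$, then $\chi\circ T=\chi(K_\tau)\chi$ for every $\chi\in\Omega$.}
\medskip

For $d<p$ the $\chi$ are the central characters of $S_d$, and this is the classical formula of Frobenius. For odd $p$, the term belonging to a simple eigenvalue of the explicit matrix $T$ is determined by $T$. This applies to the largest eigenvalue $\lambda$, whose functional we denote by $\chi_+$.

Write $N$ for the true number of covers of a given pointed curve with given tame profiles, each cover weighted by $1/|\Aut|$.

\medskip
\noindent{\bf Theorem C.} {\em
\begin{enumerate}
\item If $d<2p$, then $N=H$ for a general pointed curve of any genus.
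\item If $p$ is odd, $h=0$, and all but two of the profiles equal $\tau$, then $N=H$ for general branch points.
\item Let $p$ be odd and $d\ge2$. Fix any distinct points $y_1,\dots,y_n\in\PP^1$ with any tame profiles $\mu^i$, and add $b$ general branch points with profile $\tau$. As $b\to\infty$ with the parity required by the Riemann--Hurwitz formula,
\[ N\sim H\sim 2\,\|\chi_+\|^{-2}\,\lambda^b\prod_{i=1}^n\chi_+(K_{\mu^i}). \]
\end{enumerate}}

\subsection{Remarks}
Proper moduli of covers of degree $p$ were studied by Maugeais \cite{Mau} and by Abramovich and Romagny \cite{AR}. Our piecewise linear function is a version in families of the different function of Cohen, Temkin and Trushin \cite{CTT}. Exact differentials on inseparable components appear in the work of Brezner and Temkin \cite{BT}. The closest precursor of our data is in Hippold's paper \cite{Hi}, which uses log structures to record the vanishing of the trace form in moduli of wild covers; see also \cite{Te}. As far as we know, pinched curves, the obstruction theory, and the virtual numbers are new. Our degeneration formula follows the decomposition method of \cite{ACGS}, and we learned the use of maximal extensions of log structures from \cite{MoW}. Bouw and Osserman \cite{BO} computed certain four-point Hurwitz numbers in characteristic $p$ and studied when covers have admissible limits.

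The results have limits. We do not claim that $\cH_h(\mu,s)$ is dense in $\Hb_h(\mu,s)$. The numbers $N$ and $H$ can differ for special curves (see \ref{examples}), and outside Theorem C we do not know when they agree for general ones. When $T$ has a repeated eigenvalue, Main Theorem B does not say which orthogonal basis of that eigenspace occurs. For $p=2$ it gives no description of $\Omega$.

\subsection{Conventions}
Everything is over $\mathbf k$. Log structures are fine and saturated (fs), except in \ref{properness}. Log curves may be disconnected when they are domains, and they have log structure at their markings. Nodes and markings are called \emph{special points}. We write $\omega_C$ for the sheaf of relative \emph{log} differentials and $T_C$ for its dual; $C$ is stable if $\omega_C$ is ample. Chow groups have rational coefficients.

\section{Basics on Log Curves}

\subsection{Piecewise linear functions}\label{PL}
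Let $C/S$ be a log curve and $\gamma\in\Gamma(C,\Mb_C^{gp})$. On a geometric fiber, $\gamma$ is a function on the dual graph. It has a value in $\Mb_S^{gp}$ at each vertex and an integer slope along each edge and leg. To compare values, we apply a homomorphism $\Mb_S\to\RR_{\ge0}$ which is positive on nonzero elements.

The lifts of $\gamma$ to $M_C^{gp}$ are the frames of a line bundle $\co(-\gamma)$. The degree of $\co(\gamma)$ on a component $C_v$ is the sum of the outgoing slopes at $v$. The bundle $\co(-\gamma)$ has the connection
\[ \nabla(gm)=m\otimes(dg+g\,d\log m),\qquad m \text{ a lift of }\gamma. \]
If $\gamma$ is a section of $\Mb_C$, the structure map of $M_C$ gives a horizontal map $t:\co(-\gamma)\to\co_C$.

The slopes of $\gamma$ are bounded in terms of the multidegree of $\co(\gamma)$ and the slopes on the legs. Indeed, given an edge of nonzero slope, sum the degrees over all vertices where $\gamma$ is at least its value at the upper end of that edge. All edges leaving this set have slopes of the same sign.

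\subsection{Minimal log structures}\label{minimal}
Consider stable log curves with finitely many sections of $\Mb_C$, and possibly with a log map to another log curve. We also allow sections of $\Mb_C^{gp}$ which vanish on the component through a chosen marking. Each such family is pulled back from a unique \emph{minimal} family on the same underlying scheme, and minimality is an open condition. The minimal characteristic monoid is generated, up to saturation, by the edge lengths and by the vertex values of the sections of $\Mb_C$ and of the map, subject only to the linear relations prescribed by the slopes. See \cite[\S1]{GS} and \cite{MaW}; the result of \cite[Theorem 1.1]{Wi} holds in all characteristics.

Sections of $\Mb_C^{gp}$ lift uniquely over nilpotent thickenings. So the stack of stable log curves with such sections, over arbitrary fs log structures, is \'etale over Olsson's stack \cite{Ol} of fs log structures over the moduli stack of curves. In particular it is log smooth and normal, its locus of trivial log structure is dense, and it has the dimension of the moduli stack of curves. The same holds for its open substack of minimal objects.

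\subsection{Virtual pullbacks}\label{virtual}
A relative perfect obstruction theory defines a virtual pullback on Chow groups. Virtual pullbacks commute with projective pushforward, with flat pullback, and with each other, hence with Gysin maps. They compose when the obstruction theories form a compatible triple \cite[\S4]{Ma}. We replace base stacks by quasi-compact open substacks without mention.

\section{Pinched Curves}

\subsection{Horizontal sections}\label{horizontal}
\'Etale locally, $C$ is \'etale over $\Spec A[x]$ or over $\Spec A[x,y]/(xy-a)$. The bundle $\co(-\gamma)$ has a frame $e$ with $\nabla e=s\,e\,dx/x$, where $s$ is the slope at a special point and $s=0$ elsewhere. Then
\[ \nabla(x^ie)=(s+i)\,x^ie\,dx/x,\qquad \nabla(y^ie)=(s-i)\,y^ie\,dx/x. \]
Separate the monomials according to whether the coefficient vanishes modulo $p$. Since \'etale maps commute with relative Frobenius, we obtain the following.

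The sheaf $\co^\nabla=\ker d$ is the structure sheaf of the Frobenius twist $C^{(p)}$ of $C/S$. Locally there is a decomposition of $\co^\nabla$-modules
\[ \co(-\gamma)=\co(-\gamma)^\nabla\oplus\co(-\gamma)' \]
such that $\nabla$ is a split injection on the second summand. So the kernel, image and cokernel of $\nabla$ are $S$-flat and commute with base change. If $p\mid s$ at a special point, all sections in the image of $\nabla$ vanish there.

Similarly, $M^\nabla=\ker(d\log:M_C\to\omega_C)$ is generated by $M_S$, the units of $\co^\nabla$, and, at special points, $x^p$ and $y^p$. It makes $C^{(p)}$ a log curve over $S$.

\subsection{The construction}\label{pinch}
A \emph{depth function} is a section $\delta\in\Gamma(C,\Mb_C)$ such that at every special point $q$ of every geometric fiber, either $\delta_q=0$ or the slope of $\delta$ at $q$ is prime to $p$. This is an open condition on $S$. Given $\delta$, put
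\[ \cA=\operatorname{Coker}\Big(\co(-\delta)^\nabla\xrightarrow{\ (t,-1)\ }\co^\nabla\oplus\co(-\delta)\Big), \]
with the product
\[ (g,u)(g',u')=(gg',\ gu'+g'u+t(u)u'). \]
This is a commutative ring structure on the direct sum, because $t(u)u'=t(u')u$. It descends to $\cA$, because $(t(v),-v)(g,u)=(t(gv),-gv)$. Define
\[ \nu:\cA\to\co_C,\quad (g,u)\mapsto g+t(u);\qquad
\partial:\cA\to\omega_C(-\delta),\quad (g,u)\mapsto\nabla u. \]
Then $\nu$ is a ring homomorphism, $\partial$ is a derivation, and $t\partial=d\circ\nu$.

By \ref{horizontal}, $\cA$ is locally $\co^\nabla\oplus\co(-\delta)'$. Hence $\cA$ is $S$-flat and commutes with base change, and
\begin{equation}\label{split}
(\nu,\partial):\cA\to\co_C\oplus\omega_C(-\delta)\quad\text{is injective with $S$-flat cokernel.}
\end{equation}
The \emph{pinched curve} $C_\delta$ is the spectrum of $\cA$ over $C^{(p)}$. Since $p$-th powers in $\cA$ lie in $\ker\partial=\co^\nabla$, the maps $C\to C_\delta\to C^{(p)}$ are finite universal homeomorphisms. On a geometric fiber both $C$ and $C_\delta$ have generic rank $p$ over $C^{(p)}$, so
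\begin{equation}\label{cycle} \nu_*[C]=[C_\delta]. \end{equation}
On the open set $U_0$ where $\delta=0$, the map $\nu$ is an isomorphism. Along a component where $\delta>0$, the curve $C_\delta$ is a thickening of $C^{(p)}$ of multiplicity $p$.

Let $U_1$ be the complement of the set of special points at which $\delta=0$. It is open, because slopes are locally constant along the special locus. Give $C_\delta$ the log structure $M_C$ on $U_0$, and the pullback of $M^\nabla$ on $U_1$. On $U_0\cap U_1$ both are pulled back from $S$, so they glue. Then $\nu:C\to C_\delta$ is a log morphism. The derivation $\partial$ extends to a log derivation, by $t^{-1}d\log$ on $U_0$ and by zero on $M^\nabla$.

\subsection{Maps from pinched curves}
Let $X/S$ be a log curve. A log morphism $\phi:C_\delta\to X$ over $S$ gives
\[ f=\phi\circ\nu:C\to X,\qquad \eta=\partial\circ\phi^*:f^*\omega_X\to\omega_C(-\delta),\qquad t\eta=df. \]

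\begin{Lemma}\label{lift}
Let $f:C\to X$ be a log morphism and let $\eta:f^*\omega_X\to\omega_C(-\delta)$ satisfy $t\eta=df$. Locally on $U_1$, the pullback of any $m\in M_X$ can be written as $f^*m=m'g$, with $m'\in M^\nabla$ and $g$ a unit. The pair $(f,\eta)$ comes from some $\phi$ if and only if, on $U_1$, all the pairs
\[ (f^*z,\eta(dz)),\ z\in\co_X,\qquad (g,\,g\,\eta(d\log m)),\ m\in M_X, \]
lie in the image of $\cA$. The morphism $\phi$ is then unique.
\end{Lemma}

\begin{proof}
At a special point of $U_1$ the map $t$ vanishes, and so does $d\log f^*m$. Thus the slope of $f^*m$ is divisible by $p$, which gives the factorization. At other points it is clear.

On $U_0$ we must take $\phi=f$. On $U_1$ we must take $\phi^*z$ to be the element of $\cA$ given by the first pair, and $\phi^*m=m'\tilde g$ with $\tilde g$ given by the second. The identities required of a log morphism can be checked after applying the injection \eqref{split}, and there they hold.
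\end{proof}

\section{Pinched Admissible Covers}

\subsection{Definition}\label{def}
A \emph{pinched admissible cover} of type $(\mu,s)$ over a log scheme $S$ consists of:
\begin{enumerate}
\item a stable log curve $(X,y_1,\dots,y_n)$ of genus $h$;
\item a stable log curve $(C,x_{ij})$, with a depth function $\delta$ of slope $s_{ij}$ at $x_{ij}$;
\item a log morphism $\phi:C_\delta\to X$ such that $f$ has degree $d$, sends $x_{ij}$ to $y_i$ with contact order $\mu_{ij}$, and
\[ \eta:f^*\omega_X\to\omega_C(-\delta)\quad\text{is an isomorphism.} \]
\end{enumerate}
A log map has the same degree over all components of $X$. Indeed, at a node $xy=\ell$ of $X$, the sections $f^*x$ and $f^*y$ have opposite slopes, and the slopes of $f^*x$ sum to zero at each component contracted to the node.

If $C$ has $r$ markings and $g=1-\chi(\co_C)$, then
\begin{equation}\label{RH} 2g-2+r-\textstyle\sum s_{ij}=d(2h-2+n). \end{equation}

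A cover is \emph{minimal} if $(C,X,f,\delta)$ is minimal. The condition of Lemma \ref{lift} does not depend on the log structure of the base. So every cover is pulled back from a unique minimal one. Let $\Hb=\Hb_h(\mu,s)$ be the stack of minimal covers.

\subsection{Two open substacks}\label{open}
Where the log structure of $\Hb$ is trivial, $C$ and $X$ are smooth and $df$ has divisor $\sum s_{ij}x_{ij}$. Conversely, take a family in $\cH_h(\mu,s)$. At a wild point with invariants $\mu,s$ we have $f^*z=x^\mu g$, with $p\mid\mu$ and $dg\in x^s\omega_C$. So $g\in\co^\nabla+x^s\co_C=\cA$, and Lemma \ref{lift} applies. Thus $\cH_h(\mu,s)$ is the locus of trivial log structure.

The open locus $\delta=0$ parametrizes log \'etale maps, that is, tame log admissible covers. It is log \'etale over $\cMb_{h,n}$. Such a map contracts no component, since $f^*\omega_X\cong\omega_C$ is ample. Over a smooth $X$ it is an ordinary tame cover.

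\subsection{Deepest components}

\begin{Lemma}\label{deep}
Consider a geometric point of $\Hb$ of tame type with $\delta\neq0$, and a vertex $v$ at which $\delta$ is maximal. Then $C_v$ is smooth, has no markings, and is mapped inseparably onto a component of $X$. If $-s_e$ are the slopes of $\delta$ at its $n_v$ nodes, then $s_e>0$ and
\begin{equation}\label{deepdegree} \deg f^*\omega_X|_{C_v}=2g_v-2+n_v+\textstyle\sum s_e>0. \end{equation}
\end{Lemma}

\begin{proof}
The slopes at $v$ are nonzero because $\delta$ is a depth function. This excludes tame markings. By maximality the slopes on edges are negative, which excludes loops. The equality holds because $\eta$ is an isomorphism, and positivity follows from stability. Finally $df=t\eta$ vanishes on $C_v$.
\end{proof}

\section{Stacks}

\subsection{Algebraicity}\label{algebraic}
Let $\fB$ be the stack of quadruples $(M_S,C,X,\delta)$ as in (1) and (2) of \ref{def}, with $M_S$ arbitrary. By \ref{minimal} it has pure dimension
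\[ (3g-3+r)+(3h-3+n). \]
Since $C_\delta$ is flat and projective, the log morphisms $C_\delta\to X$ form an algebraic space locally of finite type over $\fB$ \cite[Proposition 2.1]{Wi}. The stack $\Hb$ is open in it.

\begin{Lemma}\label{DM}
$\Hb$ is a DM stack of finite type.
\end{Lemma}

\begin{proof}
Consider an automorphism which is trivial on the underlying pointed curves. It is given locally by a character of the minimal characteristic group. The character is trivial on the edge lengths. Because it preserves $f$, it is trivial on the values of $f$ at the vertices. It scales $\co(-\delta)|_{C_v}$ by its value on $\delta_v$, so it is trivial on $\delta_v$ because it preserves $\eta$. Thus it is trivial. Hence $\Hb$ is representable over a product of stacks of stable curves.

By \eqref{RH}, the curves $C$ form a bounded family. The multidegree of $\co(\delta)\cong\omega_C\otimes f^*T_X$ is bounded, so the slopes of $\delta$ are bounded by \ref{PL}. The contact orders of $f$ on noncontracted components are at most $d$. The others are bounded by \ref{PL}, applied to the pullback of a local coordinate on the subcurve contracted to a special point. So there are finitely many combinatorial types. For each type the underlying maps $\phi$ have bounded degree, and their log lifts form a scheme of finite type \cite[\S2]{Wi}.
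\end{proof}

\subsection{Properness}\label{properness}
Let $R$ be a complete DVR over $\mathbf k$ with algebraically closed residue field, uniformizer $\varpi$, and fraction field $K$. We allow finite extensions of $K$. Given an fs log structure $M_K$ with a chart, put $M_R=M_K\times_KR$. Every extension of $M_K$ to $\Spec R$ maps uniquely to $M_R$, and $M_R$ is a filtered union of fs extensions.

\begin{Lemma}\label{maximal}
Let $C/R$ be a pointed prestable curve whose generic fiber $j:C_K\to C$ is a log curve over $M_K$. This structure extends uniquely to a log curve structure over $M_R$, and
\[ M_C=j_*M_{C_K}\times_{j_*\co_{C_K}}\co_C. \]
\end{Lemma}

\begin{proof}
At a node $xy=a$, the smoothing parameter is $a\in M_R$ if $a\ne0$. If $a=0$, it is the given element of $M_K$, which lies in $M_R$. This proves the first assertion.

Work in the strict henselization of $C$ at a closed point. A unit on its generic fiber is a power of $\varpi$ times a unit, except at a node with $a\ne0$, where a power of $x$ may also occur. At a node with $a=0$, the powers of $\varpi$ on the two branches agree because the values at the node agree. So in all cases a section of $M_{C_K}^{gp}$ has the form $m\,x^s g$, with $m\in M_R^{gp}$, $g$ a unit, and $s=0$ at a nonspecial point. It therefore extends uniquely to $M_C^{gp}$.

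The extension lies in $M_C$ if and only if its values on the branches lie in $\Mb_R$ and its slope at a marking is nonnegative. For a section of $M_{C_K}$, this says that its image in $\co_{C_K}$ is regular on $C$.
\end{proof}

\begin{Thm}\label{proper}
$\Hb$ is proper.
\end{Thm}

\begin{proof}
Take a cover over $(K,M_K)$.

{\em Existence.} Extend $X$ to a stable pointed curve over $R$. Extend the underlying map of $f$ to a stable map $C\to X$, which is possible in every characteristic \cite{AO}. By Lemma \ref{maximal}, $f$ is a log morphism over $M_R$.

On a noncontracted component, every point over a special point of $X$ is special, because a section of $M_C$ has an isolated zero there. As $X$ is stable and the map is stable, it follows that $C$ is stable.

Let $\theta$ and $\theta'$ be local generators of $\omega_X$ and $\omega_C$. Then $\eta(\theta)/\theta'$ is a frame of $\co(-\delta)$ over $K$, that is, a section of $M_{C_K}$. Its image $df(\theta)/\theta'$ is regular on $C$. By Lemma \ref{maximal}, $\delta$ and the isomorphism $\eta$ extend, and $t\eta=df$. All of this is defined over an fs substructure of $M_R$.

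We claim that $\delta$ is a depth function. Let $q$ be a special point of the closed fiber with $\delta_q\ne0$, and suppose that the slope at $q$ is divisible by $p$.

If $q$ is the limit of a special point $q_K$, then $\delta=0$ at $q_K$. So $f(q_K)$ is special and the contact order is prime to $p$. The same then holds at $q$, so $df$ is invertible there, contrary to $\delta_q\ne0$.

Otherwise $q$ is a node which is smoothed over $K$. Choose $m\in M_X$ such that $d\log m$ generates $\omega_X$ at $f(q)$. Since $t$ vanishes at $q$, we can write $f^*m=m'g$ as in Lemma \ref{lift}. Over $K$, the section $g\,\eta(d\log m)$ lies in the image of $\nabla$. The cokernel of $\nabla$ is flat, so this remains true over $R$. By \ref{horizontal} the section vanishes at $q$. But it is a generator. This proves the claim.

The pairs of Lemma \ref{lift} lie in $\cA$ over $K$, hence over $R$ by \eqref{split}. So $\phi$ extends.

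{\em Uniqueness.} The stable curves $C$ and $X$ are unique, and so is the underlying map $f$. Over $M_R$, the log morphism $f$ and the pair $(\delta,\eta)$ are unique by Lemma \ref{maximal}, and they determine $\phi$. So two extensions become isomorphic over a common fs log structure, and they have the same minimal model.
\end{proof}

\section{Perfect Obstruction Theory}

\subsection{}\label{POT}
Let $\pi:C_\delta\to\Hb$ be the universal pinched curve. It is pulled back from a flat family over $\fB$, and $\Hb\to\fB$ is strict. So the differential of $\phi$ gives a map $\phi^*\omega_X\to\pi^*L_{\Hb/\fB}$. By the projection formula this is the same as a map
\begin{equation}\label{E} (R\pi_*\phi^*T_X)^\vee\to L_{\Hb/\fB}. \end{equation}
Consider a square-zero extension over $\fB$ with ideal $I$. It thickens $C_\delta$ strictly, with ideal $\pi^*I$ by flatness. Since $X$ is log smooth, the extensions of $\phi$ form a torsor under $\phi^*T_X\otimes\pi^*I$ \cite[3.9]{Ka}. As in \cite[7.1]{Ki} and \cite[\S5]{GS}, it follows that \eqref{E} is an obstruction theory in the sense of \cite{BF}. That argument does not use reducedness of the domain. The theory is perfect because $\pi$ is flat and projective with fibers of dimension one.

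We define $[\Hb]^\vir$ to be the virtual pullback of $[\fB]$.

\subsection{Proof of Main Theorem A}
By \ref{open}, Lemma \ref{DM} and Theorem \ref{proper}, only the assertions about $[\Hb]^\vir$ remain.

The number $\chi(\cA)$ is locally constant on $\fB$, so we may compute it where the log structure is trivial. There $\cA=\co^\nabla+\co_C(-\sum s_{ij}x_{ij})$, of colength $\sum(s_{ij}-\lceil s_{ij}/p\rceil)$ in $\co_C$. Together with \eqref{cycle}, this gives
\[ \chi(\phi^*T_X)=1-g-\sum\big(s_{ij}-\lceil s_{ij}/p\rceil\big)-d(2h-2+n). \]
Adding $\dim\fB$ and using \eqref{RH} gives the stated dimension.

At a point of $\cH_h(\mu,s)$, deformations of $C$ change the obstruction through a map $H^1(T_C)\to H^1(\phi^*T_X)$. It is induced by a map of coherent $\co^\nabla$-modules which is generically an isomorphism, so it is surjective. Hence $\cH_h(\mu,s)$ is unobstructed and its virtual class is its fundamental class. \hfill$\Box$

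\section{The Degeneration Formula}

From now on all types are tame.

\subsection{}
Let $X_0$ be a stable $n$-pointed curve of genus $h$ with smooth components $X_a$, any two of which meet at most once.

\begin{Thm}\label{glue}
We have
\[ H_h(\mu^1,\dots,\mu^n)=\sum_{w}\ \prod_{q}z_{w^q}\ \prod_a H(X_a). \]
Here $w$ assigns a tame partition $w^q$ of $d$ to each node $q$ of $X_0$, and $H(X_a)$ is the virtual Hurwitz number of $X_a$ with the profiles $\mu^i$ and $w^q$ at its special points.
\end{Thm}

Covers which are inseparable or wild over the nodes do exist in $\Hb$. The main point is that they contribute nothing. The proof occupies \ref{decomposition}--\ref{product}.

\subsection{Decomposition}\label{decomposition}
Choose a smoothing $\cX\to\Delta$ of $X_0$ with regular total space, over a smooth curve with parameter $\ell$ at $0$. Give $\Delta$ the log structure at $0$. The fs base change $\Hb_\Delta$ is proper over $\Delta$ and has the obstruction theory \eqref{E}. The number $H_h\prod_i|\Aut\mu^i|$ is the degree of $0^![\Hb_\Delta]^\vir$.

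The components $X_a$ and the sections $y_i$ form a simple normal crossings divisor in $\cX$. Its components pull back under $f$ to sections $\gamma_c$ of $\Mb_C$, with $\sum_a\gamma_a=\bar\ell$. Let $\fT$ be the stack of minimal data $(C,\delta,(\gamma_c))$ over $\Delta$, with this relation and the prescribed slopes at the markings. It is \'etale over the base stack of \eqref{E}, and $\Hb_\Delta\to\fT$ is strict. Write the divisor of $\ell$ on $\fT$ as $\sum_\sigma m_\sigma[\fT_\sigma]$. By \ref{virtual}, $0^![\Hb_\Delta]^\vir$ is the sum of the virtual pullbacks of the $m_\sigma[\fT_\sigma]$. We discard those $\sigma$ over which $\Hb_\Delta$ is empty.

At the generic point of $\fT_\sigma$ the characteristic monoid is $\NN$. This gives a graph $\Gamma_\sigma$ with integer-valued functions $\delta$ and $\gamma_c$. Let $\fD_\sigma$ be the finite cover of $\fT_\sigma$ obtained by normalizing and labeling the graph. Over $\fD_\sigma$, the universal curve is divided by nodes $q_e$ into curves $C_v$, indexed by the edges and vertices of $\Gamma_\sigma$. The $C_v$ may themselves be nodal.

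The order of vanishing along $\fT_\sigma$ is a homomorphism $\Mb\to\NN$ on $\fD_\sigma$. Let $M'\subset M$ be the preimage of $0$. Then $C_v$, marked at its nodes $q_e$ as well, is a log curve over $M'$. Its log structure consists of the sections of $M_C|_{C_v}$ whose value at the vertex $v\in\Gamma_\sigma$ is zero. Sections with positive value at $v$ map to zero in $\co_{C_v}$.

Suppose that $f$ is nonconstant on some fiber of $C_v$, so that the image contains some $X_a$. Then $\gamma_c(v)=0$ for $c\ne a$, and $\gamma_a(v)=m_\sigma>0$. Therefore $f$ restricts to a log map from $C_v$ to the log curve $X_a$, marked at its special points.

\subsection{The case $\delta\ne0$ on $\Gamma_\sigma$}\label{vanishing}
We show that the virtual pullback of $[\fD_\sigma]$ vanishes.

Let $v\in\Gamma_\sigma$ be a vertex where $\delta$ is maximal. As in Lemma \ref{deep}, it has no legs or loops, its outgoing slopes $-s_e$ are negative, and \eqref{deepdegree} holds. So $C_v$ maps onto some $X_a$. If $X_c$ meets $X_a$, then $\co(\gamma_c)$ has positive degree on $C_v$, so $v$ has at least one edge $e_1$.

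Put $L=\co(-\delta)|_{C_v}$. Since $t=0$ on $C_v$, restriction gives a surjection from $\cA$ onto the square-zero extension
\[ \co_{Z}=\co_{C_v}^\nabla\oplus L/L^\nabla . \]
By \ref{horizontal}, $Z$ is flat over the base. Give it the log structure pulled back from $C_v^{(p)}$. A local equation of $X_a$ pulls back under $\phi$ to a unit times a section of $M^\nabla$ with positive value at $v$, so it vanishes on $Z$. Thus $\phi$ restricts to a log map $\phi':Z\to X_a$. The associated map $\eta':f^*\omega_{X_a}\to\omega_{C_v}\otimes L$ is an isomorphism.

These restricted data have their own moduli stack. Let $\delta_1$ be the value of $\delta$ on the component of $C_v$ through $q_{e_1}$, and put $\delta'=\delta-\delta_1$. Then $L$ is the tensor product of $\co(-\delta')$ with a line bundle from the base. Let $\fV$ be the stack of minimal data $(C_v,\delta',(\gamma_c)_{c\ne a})$, with the given slopes at the markings, together with a line bundle on the base. By \ref{minimal} it is log smooth, and
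\[ \dim\fV=3g_v-3+n_v-1. \]
Let $\cV\to\fV$ parametrize the log maps $\phi':Z\to X_a$ which induce the $\gamma_c$ and for which $\eta'$ is an isomorphism. As in Lemma \ref{DM}, $\cV$ is a DM stack; the automorphisms of the line bundle are killed by $\eta'$. As in \ref{POT}, it has the relative perfect obstruction theory $(R\pi_*\phi'^*T_{X_a})^\vee$.

Where the log structure of $\fV$ is trivial, $L\cong\co(\sum s_eq_e)$, and $L^\nabla$ is a line bundle of degree $\sum\lfloor s_e/p\rfloor$ on $C_v^{(p)}$. So
\[ \chi(\co_Z)=1-g_v+\sum\big(s_e-\lfloor s_e/p\rfloor\big). \]
By \eqref{deepdegree} and the argument for \eqref{cycle}, the virtual dimension of $\cV$ is
\begin{equation}\label{negative}
\dim\fV+\chi(\co_Z)-\Big(2g_v-2+n_v+\sum s_e\Big)=-1-\sum\lfloor s_e/p\rfloor<0.
\end{equation}

The map $\phi^*T_{\cX/\Delta}\to\phi'^*T_{X_a}$ is surjective. Its kernel is flat over the base and supported on curves, so its derived pushforward is perfect in degrees $[0,1]$. We obtain a compatible triple of perfect obstruction theories for
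\[ \Hb_\Delta\times_\fT\fD_\sigma\to\cV\times_\fV\fD_\sigma\to\fD_\sigma. \]
It suffices to show that the virtual pullback of $[\fD_\sigma]$ to the middle term vanishes.

Choose a projective toroidal resolution $\fV'\to\fV$. The generic points of $\fD_\sigma$ map to the locus of trivial log structure, over which this is an isomorphism. So there is a projective birational map $\fD'\to\fD_\sigma$ such that $\fD'$ maps to $\fV'$. By compatibility with pushforward we may replace $\fD_\sigma$ by $\fD'$.

Since $\fV'$ is smooth, the graph $i:\fD'\to\fV'\times\fD'$ is a representable local complete intersection morphism, and $i^![\fV'\times\fD']=[\fD']$. The class in question is therefore
\[ i^!\big([\cV\times_\fV\fV']^\vir\times[\fD']\big). \]
By \eqref{negative}, the first factor is a class of negative dimension on a DM stack. So it is zero.

\subsection{The case $\delta=0$ on $\Gamma_\sigma$}\label{product}
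Now $\delta$ has slope zero at each $q_e$, so it vanishes there. Thus $f$ is log \'etale at $q_e$, with a contact order $w_e$ prime to $p$. On each $C_v$, the bundle $f^*\omega_X$ has the degree of $\omega_C$, which is positive. So $C_v$ maps onto a component $X_a$, and $\gamma_c(v)=0$ for $c\ne a$. Since $w_e\ne0$, the two ends of $e$ lie over different components, and $f(q_e)$ is a node of $X_0$. The $w_e$ over a node $q$ form a tame partition $w^q$ of $d$.

Fix $w$. Let $\fD$ be the cover of the union of the corresponding normalized divisors which labels the edges by the parts of the $w^q$. It has degree $\prod_q|\Aut w^q|$. Let $\cP$ be the product over $a$ of the stacks of pinched admissible covers of the fixed curves $X_a$. Let $\fW$ be the product of their base stacks of minimal data $(C_a,\delta,(\gamma_c))$. Cutting at the $q_e$ gives a map $\fD\to\fW$.

At each node of $X_0$ choose coordinates with $xy=\ell$. Let $\fW^\ev\to\fW$ be the torsor which chooses, for each $e$, lifts $\tilde x$ and $\tilde y$ of the corresponding functions $\gamma_c$ to the log structures at the two markings given by $q_e$. Let $\fD^\ev\to\fD$ be the torsor which chooses such lifts at the node $q_e$, with $\tilde x\tilde y=\ell$. A log map from the glued curve is the same as log maps from the pieces which agree at the $q_e$. So
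\[ \Hb_\Delta\times_\fT\fD=\cP\times_{\fW^\ev}\fD^\ev . \]
The obstruction theories relative to $\fD^\ev$ and to $\fW^\ev$ agree. Both are given by the subsheaf of $\phi^*T_X$ of sections vanishing at the $q_e$.

We describe $\fD^\ev\to\fW^\ev$ over a small smooth chart $\Spec B$, with $B$ a normal domain. Choose coordinates $\xi',\xi''$ at the two markings given by $q_e$. Write $\tilde x=g'\xi'^{w_e}$ and $\tilde y=g''\xi''^{w_e}$, and put $g_e=g'g''$, a section of the log structure of $\Spec B$. To glue is to choose smoothing parameters $\ell_e=\xi'\xi''$ in the log structure of the base, with
\[ g_e\,\ell_e^{w_e}=\ell . \]
The universal fs solution is $\Spec\tilde B$, where $\tilde B$ is the normalization of $B[\ell,(\ell_e)]$ in the \'etale algebra of degree $\prod w_e$ which these equations define over $\operatorname{Frac}(B)(\ell)$. Its log structure is the minimal one, by \ref{minimal}. The pullback of $\fD^\ev$ is the reduced locus where all $\ell_e$ vanish.

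Grade $\tilde B$ by $\deg\ell=1$ and $\deg\ell_e=1/w_e$. This locus is the spectrum of the degree zero part, which is finite over $B$. Its components are the divisors lying over the divisor $\ell=0$ of $\Spec B[\ell]$, and their ramification indices are the $m_\sigma$. Hence $\fD^\ev\to\fW^\ev$ is finite, and the cycle $[\fD^\ev]$, weighted by the $m_\sigma$, pushes forward to $\prod w_e\cdot[\fW^\ev]$.

By \ref{virtual}, the contribution of $w$ is
\[ \frac{\prod_ew_e}{\prod_q|\Aut w^q|}\,\deg[\cP]^\vir . \]
Finally, $\deg[\cP]^\vir=\prod_i|\Aut\mu^i|\prod_q|\Aut w^q|^2\prod_aH(X_a)$. This proves Theorem \ref{glue}. \hfill$\Box$

\subsection{True numbers}
The same computation recovers the familiar inequality from tame patching.

\begin{Cor}\label{patch}
A general fiber $X$ of $\cX\to\Delta$ satisfies
\[ N(X)\ge\sum_w\prod_qz_{w^q}\prod_aN(X_a). \]
\end{Cor}

\begin{proof}
The open substack $\delta=0$ of $\Hb_\Delta$ is log \'etale over $\Delta$, and it is flat, quasi-finite and separated. By \ref{product}, applied to this substack, its special fiber has the degree on the right, once the labelings are divided out. A general fiber has at least this degree.
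\end{proof}

For the same reason, $N$ is largest for a general pointed curve.

\section{Hurwitz Numbers}

\subsection{Two cases without inseparable covers}\label{good}
The locus $\delta\ne0$ is closed in $\Hb$, and $\Hb$ is proper. If this locus misses one fiber over $\cMb_{h,n}$, it therefore misses the general fiber, and then $N=H$ for a general curve.

\begin{Lemma}\label{small}
Let $d<2p$, and let each component of the normalization of $X$ be a line with three special points. Then $\delta=0$ for every cover of $X$.
\end{Lemma}

\begin{proof}
Otherwise take $C_v$ as in Lemma \ref{deep}. It is purely inseparable of degree $p$ over a line, so $C_v\cong\PP^1$. It has $n_v\ge3$ nodes $q_e$, and \eqref{deepdegree} gives $\sum s_e=p+2-n_v<p$.

Choose a coordinate $z$ on the target line such that $\infty$ is not special and is not the image of any $q_e$. Let $\theta=dz/\prod(z-a_i)$, where the $a_i$ are the three special points. Identify $\co(-\delta)|_{C_v}$ with $\co(\sum s_eq_e)$, so that $\nabla=d$. Then $\eta(dz)$ is an exact rational form, and so is $\eta(\theta)$ because $f^*z$ is a $p$-th power.

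The form $\eta(\theta)$ has poles of order $s_e+1$ at the $q_e$, no other poles, and a zero of order $p$ over $\infty$. Integrating its principal parts gives $\eta(\theta)=du$ with $\deg u=\sum s_e<p$. The differential of a function of degree less than $p$ has no zero of order $p$.
\end{proof}

\begin{Lemma}\label{chain}
Let $X$ be a chain of $b\ge1$ lines, with markings $y_1,y_2$ at its ends and one further marking $z_j$ on each line. Suppose that the profile at each $z_j$ is $(1^d)$, or is $\tau$ with $p$ odd. Then $\delta=0$ for every cover of $X$.
\end{Lemma}

\begin{proof}
Let $\gamma\in\Gamma(C,\Mb_C)$ be the pullback of the divisor $\sum z_j$, and put $\epsilon=\delta+\gamma$. Since $\omega_X\cong\co(\sum z_j)$, we have $\omega_C\cong\co(\epsilon)$. The slope of $\epsilon$ on a leg over $z_j$ is its contact order, $1$ or $2$. Delete these legs from the dual graph. At a vertex $v$, of remaining valence $n_v$, we get
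\begin{equation}\label{balance} 2g_v-2+n_v=c_v+\sum(\text{outgoing slopes of }\epsilon), \end{equation}
where $c_v$ counts the deleted legs of contact order $2$.

Now repeatedly delete a vertex of genus $0$ and valence $1$ together with its edge, and add its $c_v$ to that of its neighbor. This preserves \eqref{balance}.

Let $\psi$ be the pullback of the function on the graph of $X$ which has slope $1$ along the path from $y_1$ to $y_2$ and slope $0$ on the legs $z_j$. The slopes of $\psi$ sum to zero at every vertex. By induction they vanish on every deleted edge. Since $\psi$ has nonzero slopes at a noncontracted component, no such component is deleted. Each connected component of $C$ contains a noncontracted component, so $n_v\ge1$ at every remaining vertex. Each deleted tree is contracted by $f$, and $f(C_v)$ contains at most one $z_j$. Hence $c_v\le1$.

Let $v$ be a remaining vertex at which $\epsilon$ is maximal. If all its slopes were negative, \eqref{balance} would give $2g_v-2+2n_v\le1$. Then $g_v=0$ and $n_v=1$, which is excluded. So $\epsilon$ has slope zero at some special point $q$ of $C_v$.

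If $\delta_q\ne0$, the slope of $\delta$ at $q$ is prime to $p$, while that of $\gamma$ is divisible by $p$ by Lemma \ref{lift}. This is impossible. So $\delta_q=0$, the map $f$ is log \'etale at $q$, and $\gamma$ has slope zero there. Thus $f(q)$ is none of the $z_j$, and $\epsilon_v=0$.

It follows that $\delta$ vanishes on all noncontracted components. By Lemma \ref{deep}, $\delta=0$.
\end{proof}

\subsection{Proof of Main Theorem B}
Define a commutative product on $V$ by
\[ \langle K_\mu\star K_\nu,K_\rho\rangle=H_0(\mu,\nu,\rho). \]
It is associative, by Theorem \ref{glue} applied to the degenerations of a four-pointed line.

By Lemma \ref{chain} with $b=1$, the numbers $H_0(\mu,\nu,(1^d))$ and, for odd $p$, $H_0(\mu,\nu,\tau)$ are true numbers of covers. By the Riemann--Hurwitz formula, each connected component of such a cover is $x\mapsto x^a$ or $x\mapsto\big(c\,x^a(x-1)^{a'}\big)^{\pm1}$, with $a$, $a'$ and $a+a'$ prime to $p$. The second map has a single further critical point, at $a/(a+a')$, and it is simple. So these covers and their automorphisms are listed exactly as in characteristic zero. It follows that $1$ is the unit for $\star$, and that $K_\tau\star$ is the operator $T$ when $p$ is odd.

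The operators $K_\mu\star$ commute and are self-adjoint for a positive definite form. So $V$ has an orthogonal basis of idempotents $e_\chi$. The dual basis $\Omega$ consists of algebra homomorphisms $\chi:V\to\RR$, and
\[ \langle e_\chi,1\rangle=\langle e_\chi,e_\chi\rangle=\|\chi\|^{-2}. \]
Being homomorphisms, the $\chi$ satisfy $\chi\circ T=\chi(K_\tau)\chi$.

For $h=0$, degeneration to a chain gives $H_0=\langle K_{\mu^1}\star\dots\star K_{\mu^n},1\rangle$. This is the stated formula.

Let $h\ge1$ and $n\ge1$. Splitting off a three-pointed line shows that an additional profile $(1^d)$ does not change $H_h$. Add two such profiles, and degenerate to a triangle formed by a curve of genus $h-1$ and two three-pointed lines, each carrying one new marking. This gives
\[ H_h(\mu^1,\dots,\mu^n)=\sum_\nu z_\nu\, H_{h-1}(\mu^1,\dots,\mu^n,\nu,\nu), \]
and the formula follows by induction on $h$.

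For $n=0$, degenerate to the union of curves of genus $1$ and $h-1$, and use the orthogonality of $\Omega$. \hfill$\Box$

\subsection{Proof of Theorem C}
Parts (1) and (2) follow from \ref{good}. We prove (3).

The matrix $T$ is nonnegative. It is irreducible, because an integer $m\ge2$ prime to $p$ is a sum of two positive integers prime to $p$: take $1+(m-1)$, or $2+(m-2)$ if $m\equiv1\pmod p$. It anticommutes with the sign involution $K_\nu\mapsto\operatorname{sgn}(\nu)K_\nu$. By the Perron--Frobenius theorem, $\pm\lambda$ are simple eigenvalues and all others are smaller in absolute value. The corresponding idempotents $e_\pm$ are exchanged by the involution, and $e_+$ has positive coordinates. The asymptotics of $H$ now follow from Main Theorem B.

Let $N_b$ be the $n$-linear form on $V$ given by the true numbers with $b$ general simple branch points. By (2), $N_b(1,\dots,1)=\langle T^b1,1\rangle$.

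Attach at each $y_i$ a line with $k_i\ge2$ general simple branch points. Corollary \ref{patch} and (2) give
\[ N_b(T^{k_1}1,\dots,T^{k_n}1)\le\langle T^{\,b+\sum k_i}1,1\rangle . \]
Every $K_\nu$ occurs in some $T^k1$ with $k\ge2$. So the forms $A_b=\lambda^{-b}N_b$ are bounded.

Next let one simple branch point approach $y_i$. By Corollary \ref{patch}, the form
\[ D_{b,i}=A_{b+1}-\lambda^{-1}A_b\circ T_i \]
has nonnegative entries, where $T_i$ is $T$ acting on the $i$-th argument. So $A_b(e_+,\dots,e_+)$ increases to a finite limit $c$, and $D_{b,i}(e_+,\dots,e_+)\to0$. As $e_+$ is positive, $D_{b,i}\to0$.

Evaluate this on idempotents $(e_1,\dots,e_n)$ with $T$-eigenvalues $E_1,\dots,E_n$. We find $A_b(e_1,\dots,e_n)\to0$ if some $|E_i|<\lambda$ or some $E_i\ne E_j$. The Riemann--Hurwitz formula gives $A_b(e_-,\dots,e_-)=(-1)^bA_b(e_+,\dots,e_+)$. So, for $b$ of the required parity,
\[ A_b(K_{\mu^1},\dots,K_{\mu^n})\to2c\prod_i\chi_+(K_{\mu^i}). \]
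Taking all $\mu^i=(1^d)$ shows that $c=\|\chi_+\|^{-2}$. \hfill$\Box$

\subsection{Examples}\label{examples}
For $d=p=2$ the space $V$ is a line, and $H_h=2^{h-1}$. This is the weighted number of \'etale double covers of an ordinary curve. A curve of $2$-rank $h'<h$ has only $2^{h'-1}$. The difference is carried by inseparable points of $\Hb$.

For $d=p=3$ we have $K_\tau\star K_\tau=3$, so $\chi(K_\tau)=\pm\sqrt3$ and $\|\chi\|^2=12$. With an even number $b$ of simple branch points, $H_h=2\cdot12^{h-1}\,3^{b/2}$.

For $d=p=5$ the characteristic polynomial of $T$ is $(x^2-4)(x^4-75x^2+500)$. Its roots are distinct, so $T$ determines all the numbers $H_h$. Here $\lambda\approx8.22$, against $10$ in characteristic zero.

\end{document}
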